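# Measure rigidity on the circle below positive entropy

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\mu$ be a measure on the circle that is invariant and ergodic under $r\ge5$ multiplicatively independent integers. By the Rudolph–Johnson theorem, $\mu$ is Lebesgue measure if $-\log\mu(B(x,2^{-k}))$ grows linearly in $k$. We show that growth of order $k^{1-\delta}$ along a subsequence is enough, where $\delta>0$ depends only on the multipliers. We also show that, for every $0<\alpha\le1$, the same conclusion holds when the upper limit of $-k^{-\alpha}\log\mu(B(x,2^{-k}))$ is positive and finite. Neither hypothesis requires positive entropy. The proofs find long convolutions of two-point measures inside the set of $\mu$-typical points.

## 1. Introduction

Let $\lambda$ be Lebesgue measure on $\mathbb T=\mathbb R/\mathbb Z$, and put $\sigma_n(x)=nx \pmod 1$. Fix multiplicatively independent integers $g_1,\dots,g_r\ge2$, which may have common factors, and let $\Sigma$ be the semigroup they generate. Measures are Borel probability measures. *Invariant* and *ergodic* refer to the action of all of $\Sigma$. Logarithms are to base 2.

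Furstenberg's conjecture says that for $r\ge2$ the only nonatomic invariant measure is $\lambda$. Write
$$I_\mu(x,k)=-\log\mu\big(B(x,2^{-k})\big).$$
Rudolph [14] and Johnson [8] proved the conjecture for ergodic measures of positive entropy, that is, when $I_\mu(x,k)$ grows linearly. We replace linear growth by a smaller power.

THEOREM 1.1. *Let $r\ge5$. There is $\delta>0$, depending only on $\Sigma$, with the following property. If $\mu$ is invariant and ergodic, and*
$$\limsup_{k\to\infty}\frac{I_\mu(x,k)}{k^{1-\delta}}>0$$
*on a set of positive measure, then $\mu=\lambda$.*

The scales at which the information is large may depend on $x$ and may be arbitrarily sparse. The theorem has an immediate covering form.

COROLLARY 1.2. *Let $r\ge5$. An ergodic invariant measure other than $\lambda$ is carried by countably many sets, each of which can be covered by $2^{k^{1-\delta}}$ intervals of length $2^{-k}$ for all large $k$.*

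Our second theorem reaches every positive power of $k$, provided that this power is the true order of growth. Call a nondecreasing function $\varphi:[1,\infty)\to(0,\infty)$ a *gauge* if $\varphi(2t)\le C\varphi(t)$ and $\varphi(Ct)\ge2\varphi(t)$ for some constant $C$. For instance, $t^\alpha$ is a gauge for every $\alpha>0$.

THEOREM 1.3. *Let $r\ge5$ and let $\varphi$ be a gauge. If $\mu$ is invariant and ergodic, and*
$$0<\limsup_{k\to\infty}\frac{I_\mu(x,k)}{\varphi(k)}<\infty$$
*on a set of positive measure, then $\mu=\lambda$.*

The case $\varphi(t)=t$ is the Rudolph–Johnson theorem for $\Sigma$. For $0<\alpha<1$, the theorem says that no ergodic measure has stretched exponential complexity of exact order $\exp(k^\alpha)$.

These results do not settle Furstenberg's conjecture. They need five generators, and they say nothing about measures for which $I_\mu(x,k)=k^{o(1)}$.

1.1. *Background.* Furstenberg [5] classified the closed invariant sets. Lyons [13] obtained the first results on measures, and the theorems of Rudolph and Johnson followed. Host [7] gave a pointwise version. Lindenstrauss, Meiri and Peres [12] extended Host's method by showing that repeated convolution raises positive entropy towards its maximum. Convolution preserves zero entropy, so their bootstrap cannot start there.

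Bourgain, Lindenstrauss, Michel and Venkatesh [1] proved a finitary Rudolph–Johnson theorem for two generators. Its error term is useful only when the entropy at scale $2^{-k}$ exceeds roughly $k/\log k$. Einsiedler and Fish [3] removed the entropy hypothesis for semigroups of polynomial growth, and these are never finitely generated.

Two recent papers concern zero entropy. Hochman [6] proved that almost every point for a nonatomic ergodic $\sigma_p$-invariant measure has a dense $\sigma_q$-orbit, when $p$ and $q$ are independent. Kadyrov [9] proved that for $r\ge5$ invariant measures cannot concentrate near $0$, and deduced that distal ergodic measures have finite support. Two statements from his preprint, reproduced in Section 3, are our Diophantine input. The polytopes used below are also his.

Our strategy keeps the idea of [12] that a long convolution must be close to $\lambda$, but it finds the convolution factors inside $\mu$. They come from repeatedly replacing a set $A$ by $A\cap(A+\theta)$ for a popular difference $\theta$, as in Szemerédi's cube lemma [15]. The search for additive structure is also in the spirit of the product structure of Einsiedler and Katok [2]. Stretched exponential growth rates for multiparameter actions were studied by Katok and Thouvenot [10].

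1.2. *Overview.* Suppose that $\hat\mu(1)=c\ne0$. For a typical $x$, the average of $e(nx)=e^{2\pi inx}$ over a large box of multipliers $n\in\Sigma$ is close to $c$. We find numbers $\theta_1,\dots,\theta_j$ and a box on which this holds simultaneously for all $2^j$ points $x-\sum_{i\in J}\theta_i$. Averaging over $J$ bounds $|c|$ by the mean of $\prod_i|\cos\pi n\theta_i|$, which is small for large $j$.

Section 2 reduces the theorems to two propositions that pass from $j$ to $j+1$. Section 3 contains the arithmetic, and Section 4 converts it into entropy inequalities. Section 5 constructs a new difference, assuming that short blocks of digits carry little information. Sections 6 and 7 verify this assumption in the settings of Theorems 1.3 and 1.1, respectively. Section 8 lists some questions.

## 2. The bootstrap and the proofs of Theorems 1.1 and 1.3

From now on $r\ge5$. Implied constants depend only on $\Sigma$ unless indicated. We write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and $\mathbf 1=(1,\dots,1)$.

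*Cubes.* For $w\in[0,\infty)^r$ put
$$n(w)=\prod_i g_i^{\lfloor w_i/\log g_i\rfloor},\qquad s(w)=\sum_iw_i,\qquad G=\sum_i\log g_i .$$
Then $s(w)-G\le\log n(w)\le s(w)$, and $n(w)$ divides $n(w')$ when $w\le w'$ coordinatewise.

A *cube* is a set $Q=w^-+[0,k)^r$ whose side $k$ is a power of two. Its concentric triple is $3Q$. Its dyadic subcubes of side $2^{-h}k$ are the subcubes of *depth* $h$. The one containing $w$ is $Q_h(w)$, and $Q^{(h)}=Q_h(w^-)$. We subdivide $3Q$ by the same grid. Proportions and averages over cubes refer to Lebesgue measure.

Put $n^-=n(w^-)$ and $n^+=n(w^-+k\mathbf 1)$. Divide $\mathbb T$ into $n^+/n^-$ equal intervals, and let $\mathcal P_Q$ be the pullback of this partition by $\sigma_{n^-}$. If $Q'\subset Q$, then $\mathcal P_Q$ refines $\mathcal P_{Q'}$. For a measure $\nu$ define
$$H_0(\nu,Q)=\log\#\{P\in\mathcal P_Q:\nu(P)>0\},\qquad H_\infty(\nu,Q)=-\log\max_{P\in\mathcal P_Q}\nu(P).$$
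Both increase with $Q$, and $H_\infty\le H_0\le rk+G$. We omit $\nu$ when it is understood.

*Polytopes.* Let $S$ be the set of primes dividing $g_1\cdots g_r$. For $p\in S$ put
$$A_p(w)=\sum_iw_i\,\frac{\operatorname{ord}_p(g_i)\log p}{\log g_i}.$$
Then $\sum_pA_p=s$, and $A_p(w)-G\le\operatorname{ord}_p(n(w))\log p\le A_p(w)$. By multiplicative independence, the map $w\mapsto(A_p(w))_p$ is injective and no $A_p$ is proportional to $s$.

Let $y\in\mathbb R$ represent $z\in\mathbb T$. To each reduced fraction $\xi$ whose denominator $q$ is composed of primes in $S$, attach the polytope
$$P_\xi=\{w\in\mathbb R^r:\ A_p(w)\ge\operatorname{ord}_p(q)\log p\ \text{ for all }p\in S,\quad s(w)\le G-\log|y-\xi|\}.$$
Its *size* is $D=-\log(q|y-\xi|)$. These are the *polytopes of $z$*; they do not depend on the choice of $y$. We say that $z$ is *$\eta$-clean* on a cube $Q$ of side $k$ if none of its polytopes of size at least $\eta k$ meets $3Q$.

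*Sequences.* Fix a complex number $c\neq0$, and put
$$\psi_L(x)=\Big|L^{-r}\sum_{v\in\{0,\dots,L-1\}^r}e(g_1^{v_1}\cdots g_r^{v_r}x)-c\Big|.$$
Given $L$ and $\theta_1,\dots,\theta_j\in\mathbb T$, write $\theta_J=\sum_{i\in J}\theta_i$ and
$$\Psi(x,Q)=\sum_{J\subset\{1,\dots,j\}}\ \operatorname*{avg}_{w\in Q}\ \psi_L\big(n(w)(x-\theta_J)\big).$$

*Definition* 2.1. A *$j$-sequence* is a sequence of data $(Q,\nu,L,\theta_1,\dots,\theta_j)$, with $3Q\subset[0,\infty)^r$, along which the side $k$ of $Q$ tends to infinity, $L=k^{o(1)}$, and
$$\int\Psi(x,3Q)\,d\nu(x)\to0.$$

- It is *$\eta$-clean* if every $\theta_i$ is $\eta$-clean on $Q$. It is *clean* if this holds with $\eta=o(1)$.
- It is *$\varphi$-regular* if $\liminf H_\infty(\nu,Q)/\varphi(k)>0$ and there is $C_*$ such that, for each fixed $h$, eventually $H_0(\nu,Q')\le C_*\varphi(k')$ for all cubes $Q'\subset3Q$ of side $k'\ge2^{-h}k$.

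We suppress the index of the sequence and pass to subsequences freely. Let $\alpha_j$ be the supremum of $\liminf\big(\log H_\infty(\nu,Q)/\log k\big)$ over clean $j$-sequences, with $\alpha_j=-\infty$ if there are none.

The following three statements are proved in Sections 3, 6 and 7, respectively.

LEMMA 2.2. *There are $j_*$ and $\eta_*>0$, depending on $c$, such that no $j_*$-sequence is $\eta_*$-clean.*

PROPOSITION 2.3. *Let $\varphi$ be a gauge. For every $j$ there is $\eta_j>0$ such that, if an $\eta_j$-clean $\varphi$-regular $j$-sequence exists, then for every $\eta>0$ an $\eta$-clean $\varphi$-regular $(j+1)$-sequence exists.*

PROPOSITION 2.4. *There is $\delta>0$, depending only on $\Sigma$, such that $\alpha_j\ge1-\delta$ implies $\alpha_{j+1}\ge\alpha_j$.*

*Proof of Theorems* 1.1 *and* 1.3. For Theorem 1.1, put $\varphi(t)=t^{1-\delta}$. Suppose that $\mu\ne\lambda$, and choose $m\ge1$ with $c=\int e(mx)\,d\mu\ne0$. Applying the Besicovitch differentiation theorem to the translates of $\mu$ by $i/m$ gives
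$$I_{\sigma_m\mu}(mx,k)=I_\mu(x,k+\log m)+O_x(1)\quad\text{a.e.}$$
So we may replace $\mu$ by $\sigma_m\mu$ and assume that $m=1$.

Let $\pi:(\Omega,\mathbb P)\to(\mathbb T,\mu)$ be the natural extension, an ergodic $\mathbb Z^r$-action. For $k$ a power of two, let $Q=2k\mathbf 1+[0,k)^r$. Let $x_k(\omega)$ be the projection of the preimage of $\omega$ under the element $n^-\in\Sigma$. Thus $n^-x_k(\omega)=\pi(\omega)$.

Let $F$ be a bounded Borel function. By the multiparameter pointwise ergodic theorem, the averages of $F(n(w)x_k(\omega))$ over the subcubes of $[0,4k)^r$ of any fixed depth converge almost surely to $\int F\,d\mu$. We apply this to every $\psi_L$. For Theorem 1.3 we also apply it to the indicator of
$$W=\{x: I_\mu(x,t)\le C\varphi(t)\text{ for all }t\ge1\},$$
where $C$ is so large that $\mu(W)>0$. By Egorov's theorem, all these limits are uniform on a set $\Omega'$ of measure as close to 1 as we wish. The mean ergodic theorem gives $\int\psi_L\,d\mu\to0$. Hence, if $L\to\infty$ slowly enough, $\Psi(x_k(\omega),3Q)\to0$ uniformly on $\Omega'$ (here $j=0$).

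Choose $\Omega'$ and $\varepsilon>0$ so that a set of positive measure lies in infinitely many of the sets
$$\Omega_k=\{\omega\in\Omega':I_\mu(\pi\omega,k)\ge\varepsilon\varphi(k)\}.$$
By the Borel–Cantelli lemma, $\mathbb P(\Omega_k)\ge1/k$ for infinitely many powers of two $k$. For these $k$, let $\nu$ be the law of $x_k$ conditioned on $\Omega_k$. Since $n^-/n^+\le2^{-k}$,
$$H_\infty(\nu,Q)\ge\varepsilon\varphi(k)-\log k .$$
We have obtained a $0$-sequence, and it is vacuously clean.

In the case of Theorem 1.1, this gives $\alpha_0\ge1-\delta$. Proposition 2.4 then produces a clean $j_*$-sequence, contrary to Lemma 2.2.

In the case of Theorem 1.3, we check that the sequence is $\varphi$-regular. Let $Q'\subset3Q$ have side $k'\ge2^{-h}k$. For large $k$ and each $\omega\in\Omega'$, there is a point $w'$ below the lower corner of $Q'$, and within $O(k')$ of it, such that $n(w')x_k(\omega)\in W$. There are $O(k^r)$ possible values of $n(w')$. The set $W$ is covered by $O(2^{C\varphi(t)})$ intervals of length $2^{-t}$. For a suitable $t=O(k')$, the value of $n(w')$ and the interval containing $n(w')x_k$ leave $O(1)$ possible atoms of $\mathcal P_{Q'}$. Thus $H_0(\nu,Q')\le C_*\varphi(k')$, with $C_*$ independent of $h$. Now Proposition 2.3 and induction contradict Lemma 2.2. □

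## 3. Rational approximations

We use the following two results of Kadyrov.

THEOREM A ([9, Proposition 2.1]). *Let $M_i(B)$ be the maximum, over $y\in\mathbb R$, of the number of fractions $\xi$ as above with $2^i\le D<2^{i+1}$ and $0\le\operatorname{ord}_p(q)\log p\le B2^i$ for all $p\in S$. There is a constant $C$ such that, for every large integer $B$, we have $M_i(B)\le CB$ for all but $O(B^3\log B)$ indices $i$.*

By cancelling a common factor of the denominators, the same count applies when $(\operatorname{ord}_p(q)\log p)_p$ lies in any box of side $B2^i$.

THEOREM B ([9, Theorem 3.3]). *Let $r\ge5$, let $t\to\infty$, and let $y=y_t$ be real. Suppose that the mean of $\|g_1^{v_1}\cdots g_r^{v_r}y\|^2$ over the integer vectors with $0\le v_i\log g_i\le t$ tends to zero. Then there are fractions $\xi$, with denominators $q$ composed of primes in $S$, such that $\log q=o(t)$ and $|y-\xi|\le2^{-(r-o(1))t}$.*

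At any point of $P_\xi$, the slacks in the defining inequalities are nonnegative and sum to $D+G$. Hence $\operatorname{diam}P_\xi\ll D$ when $D\ge1$.

Call $z$ *flat* on $Q$ if $\|n^-z\|\le n^-/n^+$. In that case $\|n(w)z\|\le n(w)/n^+$ for all $w\in Q$. The next four facts follow directly from the definitions, for cubes of large side.

- (F1) If $z$ is flat on $Q$, then $Q$ lies in a polytope of $z$ whose size is at least the side of $Q$.
- (F2) If $3Q$ lies in a polytope of $z$, then $z$ is flat on $Q$.
- (F3) If $\|n(w)z\|<t$, then $w$ lies in a polytope of $z$ of size at least $\log(1/t)$.
- (F4) If $w$ lies in a polytope of $z$, at distance at least $C(t)$ from its boundary, then $\|n(w)z\|<t$.

LEMMA 3.1. *There is a summable sequence $\rho_i\ge0$ with the following property. Let $z\in\mathbb T$, let $R$ be a cube of side $k\ge2^i$, and let $i$ be large. The number of polytopes of $z$ that meet $R$ and have size in $[2^i,2^{i+1})$ is*
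$$\ll k2^{-i}+\rho_i(k2^{-i})^r.$$
*The number that meet $R$ and have size at least $k$ is $O(1)$.*

*Proof.* Fix a large power of two $B_0$. Let $B_i\le\infty$ be the supremum of the powers of two $B$ such that $M_i(B')\le CB'$ for all powers of two $B'\in[B_0,B]$. Then $B_i\ge B_0$ for large $i$. Put $\rho_i=B_i^{1-r}$. By Theorem A, $\sum\rho_i\ll\sum_BB^{4-r}\log B<\infty$, where $B$ runs over powers of two.

The polytopes in question that meet a cube of side $B2^i$ have $(\operatorname{ord}_p(q)\log p)_p$ in a box of side $O(B2^i)$. Covering $R$ by such cubes, with $B=\min(B_i,B_0k2^{-i})$, gives the first assertion. It also shows that $O(1)$ polytopes meeting $R$ have size comparable to $k$.

If a polytope meeting $R$ has size much larger than $k$, then one of its $|S|+1$ inequalities has slack much larger than $k$ on $R$. Two fractions $\xi\ne\xi'$ cannot have this property for the same inequality, because then $|\xi-\xi'|\prod_{p\in S}|\xi-\xi'|_p<1$. □

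In the sums below, polytopes of size at least $k$ are counted with those of size $k$, and are intersected with a bounded dilate of $R$.

LEMMA 3.2. *There is $\kappa_0>0$ such that, if $Q$ has large side and $z$ is not flat on $Q$, then $\|n(w)z\|\ge\kappa_0$ on a proportion at least $\kappa_0$ of $3Q$.*

*Proof.* Suppose not, and let $w_0$ be the lower corner of $3Q$. Along a sequence of counterexamples, Theorem B applies to $y=n(w_0)z$ with $t=3k-O(1)$. The resulting denominator divides $n^-/n(w_0)$, and
$$|y-\xi|\le2^{-(3r-o(1))k}\le n(w_0)/n^+.$$
So $z$ is flat on $Q$, a contradiction. □

Given $Q$, say that $w\in3Q$ is *$\eta$-clean for $z$ between $k_0$ and $k_1$* if every cube $Q'\ni w$ with side in $[k_0,k_1]$ satisfies $3Q'\subset3Q$, and $z$ is $\eta$-clean on $Q'$.

LEMMA 3.3. *Let $Q$ have side $k$, and let $0<\eta<1$ and $k_0\le k_1\le k$. Below, $o(1)$ tends to zero as $k_0\to\infty$ with $\eta$ fixed.*

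(a) *If $z$ is not flat on $Q$, the proportion of $3Q$ that is $\eta$-clean for $z$ between $k_0$ and $k_1$ is at least $\kappa_0-O(\eta^{-r}k_1/k)-o(1)$.*

(b) *If $z$ is $\eta'$-clean on $Q$, this proportion is at least $1-O(\eta^{-r}\eta'+k_1/k)-o(1)$.*

(c) *If $z$ is $\eta$-clean on $Q$, the proportion of $w\in Q$ with $\|n(w)z\|<t$ is at most $O(\eta)+\omega(t)$, where $\omega(t)\to0$ as $t\to0$.*

*Proof.* Discard the points within $O(k_1)$ of the boundary of $3Q$. A remaining point that is not clean lies within $O(\min(D/\eta,k_1))$ of a polytope that meets $3Q$ and has size $D\ge\eta k_0$. Each polytope accounts for volume $O((D/\eta)^r)$. Summing over $D<\eta'k$ with Lemma 3.1 proves (b).

For (a), consider only the points supplied by Lemma 3.2. By (F4), those that are not clean lie equally close to the *boundary* of the polytope. Use the previous volume bound when $D\le k_1$, and the bound $O(k_1\min(D,k)^{r-1})$ when $D>k_1$. Lemma 3.1 gives the result.

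For (c), use (F3) and sum the volumes of the polytopes with $\log(1/t)\le D<\eta k$. □

*Proof of Lemma* 2.2. Given an $\eta$-clean $j$-sequence, choose $x$ with $\Psi(x,3Q)\to0$. Since $L=o(k)$, the average of $e(n(w)(x-\theta_J))$ over $Q$ tends to $c$ for each $J$. Averaging over $J$ gives
$$|c|-o(1)\le\operatorname*{avg}_{w\in Q}\prod_{i=1}^j|\cos\pi n(w)\theta_i|\le\max_i\operatorname*{avg}_{w\in Q}|\cos\pi n(w)\theta_i|^j .$$
By Lemma 3.3(c), the right side is at most $O(\eta)+\omega(t)+(\cos\pi t)^j$. This is less than $|c|/2$ if $\eta$ and $t$ are small and $j$ is large. □

Put $\tau_i=\sum_{m\ge i}2^{i-m}\rho_m$. This sequence is also summable.

LEMMA 3.4. *Let $R$ have side $2^l$, and let $i_0\le i_1\le i_2\le l$ with $i_0$ large. Call the dyadic subcubes of side $2^{i_1}$ cells. Call a cell exceptional if $z$ is flat on some cube of side $2^{i_0}$ inside it, but not on its dyadic ancestor of side $2^{i_2}$. The proportion of exceptional cells is*
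$$\ll2^{i_2-l}+2^{l-i_0-r(l-i_1)}+2^{r(i_2-i_0)}\tau_{i_0}.$$

*Proof.* By (F1) and (F2), an exceptional cell meets a polytope of size at least $2^{i_0}$, and lies within $O(2^{i_2})$ of its boundary. A polytope of size about $2^i$ accounts for $O(1+2^{(r-1)i+\min(i,i_2)-ri_1})$ cells. So the proportion is
$$\ll\sum_{i=i_0}^l\big(2^{l-i}+\rho_i2^{r(l-i)}\big)\big(2^{-r(l-i_1)}+2^{(r-1)(i-l)+\min(i,i_2)-l}\big).$$
Expanding the product gives the bound. □

## 4. Entropy on cubes

We write $\nu_F$ for $\nu$ conditioned on $F$. The first lemma lets us identify $H_0$ with $H_\infty$ on a small family of cubes.

LEMMA 4.1. *Let $\mathcal Q$ be a family of $N\le k$ cubes of side at most $k$, and let $\nu$ be a measure. There is $\Delta=O(N\log k)$ such that, outside a set of measure $O(1/k)$, the circle splits into sets $F$ with $\nu(F)\ge2^{-\Delta}$ and*
$$H_0(\nu_F,Q)\le H_\infty(\nu_F,Q)+\Delta\quad\text{for all }Q\in\mathcal Q.$$

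*Proof.* Discard the points $x$ for which $-\log\nu(\mathcal P_Q(x))>(r+3)k$ for some $Q\in\mathcal Q$. Classify the others by the integer parts $a_Q$ of these numbers. There are at most $M=((r+3)k+1)^N$ classes. Discard those of measure less than $1/(kM)$. A remaining class $F$ meets at most $2^{a_Q+1}$ atoms of $\mathcal P_Q$, each of $\nu_F$-measure at most $kM2^{-a_Q}$. □

To *uniformize* $\nu$ on $\mathcal Q$ is to replace it by one of these measures $\nu_F$. This lowers each $H_\infty$ by at most $\Delta$. We always choose $F$ so that $\int\Psi\,d\nu$ at most doubles.

LEMMA 4.2. *Let $\mathcal L$ and $\mathcal H$ be finite families of cubes, and put $t=\sum_{Q\in\mathcal L}H_0(Q)$. Suppose that $H_\infty(Q)>t+\log(3\,\#\mathcal H)$ for all $Q\in\mathcal H$. Then some $z$ is flat on every cube of $\mathcal L$ and on no cube of $\mathcal H$.*

*Proof.* Let $x,x'$ be independent with law $\nu$, and put $z=x-x'$. With probability at least $2^{-t}$, the two points lie in the same atom of $\mathcal P_Q$ for every $Q\in\mathcal L$. Then $z$ is flat on these cubes. On the other hand, flatness on $Q$ confines $x'$ to three atoms determined by $x$, so it has probability at most $3\cdot2^{-H_\infty(Q)}$. □

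The next two lemmas say that a cube of large entropy passes a proportional share of it to many subcubes.

LEMMA 4.3. *Let $R$ have side $2^l$, let $b,h\ge0$ with $l-b-h$ large, and let $t\ge3$. The proportion of $w\in R$ with*
$$H_0(R_{b+h}(w))\le t\quad\text{and}\quad H_\infty(R_b(w))\ge2^{h+rb+r+1}t$$
*is $\ll2^{-b}+2^{rh}\tau_{l-b-h}$.*

*Proof.* Use the cells of depth $b+\lceil h/r\rceil$. There are at most $2^{h+rb+r-1}$ of them. Choose one such point $w$ in each cell that contains any. Lemma 4.2 gives a $z$ that is flat on all the chosen cubes $R_{b+h}(w)$ and on none of the cubes $R_b(w)$. Now apply Lemma 3.4. □

LEMMA 4.4. *There are constants $\kappa>0$ and $C$ with the following property. Fix $h$, let $Q$ have sufficiently large side, and suppose that $H_\infty(Q)\ge4$. Then a proportion at least $\kappa$ of the depth $h$ subcubes $Q'$ of $3Q$ satisfy*
$$H_0(Q')\ge2^{-h-C}H_\infty(Q).$$

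*Proof.* Call the other subcubes light. Let $b$ be a large constant, and use the cells of depth $h'=\min(h,\lceil h/r\rceil+b)$. Choose one light cube in each cell that contains any. If $C$ is large, their values of $H_0$ sum to at most $H_\infty(Q)/2$. Lemma 4.2 gives a $z$ that is flat on all of them but not on $Q$.

Apart from a proportion $O(2^{-b})+o(1)$ of all cells, $z$ is flat on each cell containing a light cube. This is trivial if $h'=h$, and otherwise follows from Lemma 3.4 with $i_1=i_2$. By Lemma 3.2, $z$ is flat on a proportion at most $1-\kappa_0+o(1)$ of the cells. So a proportion $\kappa_0/2$ of the cells contain no light cube. □

## 5. Adding a convolution factor

PROPOSITION 5.1. *For each $a\ge2$ there is $h_0=h_0(a)\ge2$, and for each $j$ there is $\eta_0=\eta_0(a,j)>0$, with the following property. Suppose that an $\eta_0$-clean $j$-sequence satisfies the conditions below, for a fixed $h_1$ and for numbers $E$ exceeding a fixed positive power of $k$.*

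(i) *$H_\infty(Q')\ge E$ for every subcube $Q'$ of $Q$ of depth $h_0$.*

(ii) *$H_\infty(Q^{(1)})-H_0(Q^{(a)})\to\infty$.*

(iii) *$H_0(Q')\le E/100$ for every subcube $Q'$ of $Q$ of depth $h_1$.*

*Then for every $\eta>0$ there is an $\eta$-clean $(j+1)$-sequence $(Q',\nu',L,\theta_1,\dots,\theta_{j+1})$ in which $Q'$ is a subcube of fixed depth, $3Q'\subset Q$, the measure $\nu'$ is a conditioning of $\nu$, and $\liminf H_\infty(\nu',Q')/E>0$.*

*Proof.* Let $h\ge h_1$ be a large fixed integer, to be chosen in Step 3. Put $\ell=2^{-h}k$, $w_t=w^-+t\ell\mathbf 1$ and $n_t=n(w_t)$.

*Step* 1: *a popular difference.* Let $x$ have law $\nu$. Given $x$, choose $x'$ from $\nu$ conditioned on the atom of $\mathcal P_{Q^{(a)}}$ containing $x$. Then $x'$ also has law $\nu$. There is a real number $u$ with $|u|<1/n_{2^{h-a}}$ such that
$$n(w)(x-x')=n(w)u\pmod1\qquad\text{for all }w\in Q.$$

The probability that $x-x'$ is flat on $Q^{(1)}$ is at most $3\cdot2^{H_0(Q^{(a)})-H_\infty(Q^{(1)})}$, which tends to zero by (ii). Hence, with probability $1-o(1)$, there is an integer $t$ with
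$$2^{h-a}\le t<2^{h-1},\qquad1/n_{t+1}<|u|\le1/n_t ,$$
and moreover $\Psi(x,3Q)+\Psi(x',3Q)\le\varepsilon$, for a suitable $\varepsilon=o(1)$.

Record $t$ and the atoms of $x$ and $x'$ for the five diagonal cubes of side $\ell$ between $w_{t-1}$ and $w_{t+4}$. These atoms determine $n_{t-1}x$ and $n_{t-1}x'$ modulo one to within $n_{t-1}/n_{t+4}$. Since $|n_{t-1}u|<1/4$, the record determines $u$ to within $2/n_{t+4}$. By (iii) there are at most $2^{h+E/10}$ records.

Fix a most likely record, and let $\theta$ be one of the corresponding values of $u$. We obtain a set $F$ with $\nu(F)\ge2^{-h-1-E/10}$ in which each $x$ has a partner $x'$ satisfying
$$\Psi(x,3Q)+\Psi(x',3Q)\le\varepsilon,\qquad\|n(w)(x-\theta-x')\|\le2n(w)/n_{t+4}\quad(w\in Q).\tag{1}$$

Put $\theta_{j+1}=\theta$. Let $\nu'$ be obtained by uniformizing $\nu_F$ on the subcubes of side $\ell'=\ell/16$. By (i),
$$H_\infty(\nu',Q'')\ge E/2\quad\text{for all subcubes }Q''\text{ of depth }h_0.\tag{2}$$

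We will choose $Q'$ of side $\ell'$, with $3Q'$ in the slab
$$\Lambda=\{w\in Q:s(w_{t+2})\le s(w)\le s(w_{t+3})\}.$$
On $\Lambda$ the error in (1) is $O(2^{-\ell})$, while $\psi_L$ has Lipschitz constant $2^{O(L)}$. So for any such $Q'$, (1) shows that the new data form a $(j+1)$-sequence. It remains to arrange large entropy and cleanliness.

*Step* 2: *every tube contains a cube of large entropy.* Let $\Pi$ be the hyperplane $s(w)=s(w_{t+2})+r\ell/2+\ell'/2$. At each vertex of the grid of mesh $\ell'$, the value of $s$ differs from its value on $\Pi$ by at least $\ell'/2$. Fix a unit vector $v$ with $s(v)=0$ and $A_p(v)\ne0$ for all $p\in S$.

Put $\varrho=2^{-a-3}k$, and let $w_*$ be the point where $\Pi$ meets the diagonal of $Q$. In the $(r-2)$-dimensional plane $\Pi\cap(w_*+v^\perp)$, choose
$$\gg2^{(h-a)(r-2)}\tag{3}$$
points that are $\ell$-separated and lie within $\varrho$ of $w_*$. The *tube* of such a point $w_\circ$ consists of the $O(2^h)$ subcubes of side $\ell'$ that meet the segment $w_\circ+[-\varrho,\varrho]v$. The triples of these subcubes lie in $\Lambda$.

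Suppose that $z$ is flat on every cube of a tube, and let $y$ represent $z$. Then $\|n(w)z\|\le2^{G-\ell'/2}$ along the segment. For points $w,w'$ at distance at most one, $\operatorname{lcm}(n(w),n(w'))\ll n(w)$. Hence the fraction with denominator $n(w)$ nearest to $y$ is the same number $\xi$ along the whole segment. Its reduced denominator $q$ divides $n(w)$ at both endpoints, so
$$A_p(w_\circ)-\operatorname{ord}_p(q)\log p\ge\varrho|A_p(v)|\qquad(p\in S).$$
Also $w_\circ\in P_\xi$. Moving from $w_\circ$ by a small multiple of $\varrho$ in the direction $-\mathbf 1$, we find a ball of radius $\gg\varrho$ in $P_\xi\cap Q$. By (F2), $z$ is flat on a subcube of depth $h_0$, provided $h_0$ is chosen large in terms of $a$.

Lemma 4.2 and (2) therefore force the values of $H_0(\nu',\cdot)$ on each tube to sum to at least $E/2-O_a(1)$. As $\nu'$ is uniformized, each tube contains a cube $Q'$ with $H_\infty(\nu',Q')\gg2^{-h}E$.

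*Step* 3: *some tube is clean.* Call a tube spoiled if a polytope of some $\theta_i$, of size at least $\eta\ell'$, meets the triple of one of its cubes.

For $i\le j$, the relevant polytopes have size less than $\eta_0k$. One of size about $2^m$ spoils $O(1+(2^m/\ell)^{r-2})$ tubes. By Lemma 3.1, these polytopes spoil
$$\ll j\big(2^h/\eta+\eta_0^{\,r-3}2^{h(r-2)}\big)+o(1)$$
tubes in total.

Next let $P_\xi$ be a polytope of the real number $\theta$ that meets $\Lambda$. Then $|\theta-\xi|\le2^{G-s(w_{t+2})}\le|\theta|/2$. So $0<|\xi|\le2/n_t$, and hence $q\ge n_t/2$. On $P_\xi\cap\Lambda$, the nonnegative numbers $A_p(w)-\operatorname{ord}_p(q)\log p$ therefore have sum $s(w)-\log q\ll\ell$. Thus $P_\xi\cap\Lambda$ has diameter $O(\ell)$ and spoils $O(1)$ tubes. By Lemma 3.1, the polytopes of $\theta$ spoil $O(2^h/\eta)$ tubes in total.

Choose $\eta_0$ small in terms of $a$ and $j$, and then $h$ large. Comparison with (3) shows that some tube is not spoiled. The cube found in it in Step 2 has all the required properties. □

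## 6. Sequences of exact order

*Proof of Proposition* 2.3. We apply Proposition 5.1 with $a=2$. Put $h_0=h_0(2)$, and decrease $\eta_0=\eta_0(2,j)$ so that $\eta_0\le2^{-h_0}$.

A *grid cube* is a cube in $3Q$ whose vertices lie in the grid of mesh $2^{-h}k$, for some $h$. We identify grid cubes in different terms of the sequence by rescaling. Uniformize on those with $h$ below a bound that tends slowly to infinity. After passing to a subsequence, the limit
$$f(R)=\lim H_0(R)/\varphi(k)=\lim H_\infty(R)/\varphi(k)$$
exists for every grid cube $R$. By $\varphi$-regularity, $f(Q)>0$, and $f(R)\to0$ uniformly as the relative side of $R$ tends to zero. Call $R$ *null* if $f(R)=0$.

Choose $h'$ large and $\eta_j$ small, in terms of $\eta_0$ and $j$. Let $f_0$ be the least positive value of $f$ on the subcubes of $3Q$ of depth $h'+2$. (If there is no positive value, put $f_0=1$.) Choose $h''\ge h'+2$ so that $f<f_0$ on all grid cubes of side $2^{-h''}k$.

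By Lemma 4.2, there is a $z$ that is not flat on $Q$ but is flat on every null cube with vertices in the grid of mesh $2^{-h''-h_0}k$. By Lemma 3.3(a) and (b), some point $w$ is $\eta_0$-clean between $2^{-h''}k$ and $2^{-h'}k$ for each of $z,\theta_1,\dots,\theta_j$. Round $w$ down to a point $w'$ of the grid of mesh $2^{-h''}k$, and put
$$R^h=w'+[0,2^{-h}k)^r\qquad(h'\le h\le h'').$$
All these cubes contain $w$. Along a subsequence their rescaled positions are constant.

By (F1) and the cleanliness of $z$, no subcube of $R^h$ of depth $h_0$ is null. For the same reason, a dyadic subcube of $3Q$ of depth $h'+2$ contained in $R^{h'+1}$ is not null. Therefore $f(R^{h'+1})\ge f_0>f(R^{h''})$. So there is $h\in[h',h''-2]$ with $f(R^{h+1})>f(R^{h+2})$.

Replacing $Q$ by $R^h$ gives an $\eta_0$-clean $j$-sequence. It satisfies (ii) of Proposition 5.1, and it satisfies (i) with $E$ a small fixed multiple of $\varphi(k)$. By $\varphi$-regularity, (iii) holds for large $h_1$. The resulting $(j+1)$-sequence is $\varphi$-regular, since upper bounds on $H_0$ survive conditioning. □

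## 7. Sequences of nearly linear order

We now prove Proposition 2.4. No upper bound on the entropy of small cubes is given, and we must find a cube on which such bounds hold.

Let $\alpha=\alpha_j\ge1-\delta$. Here $\delta=1/N$, where $N\ge4$ is an integer, depending only on $\Sigma$, that is chosen at the end. By diagonalization, some clean $j$-sequence has $H_\infty(Q)=k^{\alpha+o(1)}$.

*Preparation.* Fix $h$, and let $h'$ be large in terms of $h$. Uniformize on the subcubes of $3Q$ of depth $h'+h$. Lemma 4.2 gives a $z$ that is flat on all those with $H_0\le k^{\alpha-1/h}$, but not on $Q$. By Lemma 3.3(a), $z$ is $2^{-h}$-clean on some subcube $Q'$ of depth $h'$ with $3Q'\subset3Q$. By (F1), every subcube of $Q'$ of depth $h$ has $H_0>k^{\alpha-1/h}$.

Replace $Q$ by $Q'$ and diagonalize in $h$. We may thus assume that all subcubes of $Q$ of depth $2i_1$ have $H_\infty\ge k^{\alpha-o(1)}$, where $i_1\to\infty$ slowly.

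Write $k=2^n$. Fix $0<\gamma<1/(8r)$, and put $m=\lfloor\gamma n\rfloor$. Uniformize on all subcubes of depth at most $m$; here $\Delta\le k^{1/4}$. For these subcubes define
$$X(R)=\max\{\log H_0(R),\ \alpha(n-m)\},\qquad Y(R)=X(R)+\operatorname{depth}(R).$$
We call $\alpha(n-m)$ the *floor*. It exceeds $n/2$, so $H_\infty(R)\ge2^{X(R)-1}$ whenever $X(R)$ is above the floor. For $w$ uniform in $Q$, put $X_i=X(Q_i(w))$ and $Y_i=Y(Q_i(w))$. The sequence $X_i$ is nonincreasing.

By Lemma 3.3(b) and Markov's inequality, uniformly for $i_1\le i\le m$, with probability $1-o(1)$ each $\theta_1,\dots,\theta_j$ is $o(1)$-clean on $Q_i(w)$ and $\int\Psi(x,3Q_i(w))\,d\nu=o(1)$. Call such cubes *admissible*. They form clean $j$-sequences, so the definition of $\alpha$ and the preparation give
$$X_i=\alpha n+o(n)\quad(i\le2i_1),\qquad\mathbf EX_i=\alpha(n-m)+o(n)\quad(m-N\le i\le m).\tag{4}$$

LEMMA 7.1. *Let $i$ be uniform on $[i_1,m-N]$ and independent of $w$. There is $C_1$, depending only on $\Sigma$, such that for large $k$*
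$$\mathbf E|Y_{i+h}-Y_i|\le C_1\qquad(1\le h\le N).$$

*Proof.* Fix $h$ and put $Z_i=Y_i-Y_{i+h}=X_i-X_{i+h}-h$. Telescoping and (4) give $\mathbf EZ_i\ge-\delta h-o(1)\ge-1-o(1)$ for random $i$. So it suffices to bound the average of $\mathbf EZ_i^+$ by a constant independent of $h$, $N$ and $\gamma$.

Let $R$ be a subcube of depth $i-b$, and let $x$ be at least the floor. Lemma 4.3 gives
$$\mathbb P\big(X_{i+h}\le x,\ X_i\ge x+h+rb+r+2\ \big|\ w\in R\big)\ll2^{-b}+2^{rh}\tau_{n-i-h}.\tag{5}$$

We first treat large values of $Z_i$. Take $b=\min(i,\lceil2\log n\rceil)$, and sum (5) over the $O(n)$ relevant integers $x$. For a suitable integer $D_1=O(\log n)$, this bounds $\mathbf E(Z_i-D_1)^+$. Summing over $i$ gives
$$\sum_i\mathbf E(Z_i-D_1)^+\ll n\Big(2^{-i_1}+\frac1n+2^{rh}\sum_{l\ge n/2}\tau_l\Big)=o(m).$$

Next let $D$ be an integer in $[D_0,D_1]$, and take $b=\lceil6\log D\rceil$. The constant $D_0$ is chosen so that $rb+r+3\le D$. If $Z_i\ge D$, then the event in (5) occurs with $x=\lceil X_i\rceil-h-D$. Given $R$, this $x$ takes $O(D^3)$ values on the event $X_{i-b}-X_i\le D^3$. Also, by (4),
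$$\sum_{i\ge b}(X_{i-b}-X_i)\le2bm.$$
Markov's inequality and (5) therefore give
$$\sum_i\mathbb P(Z_i\ge D)\ll b+\frac{bm}{D^3}+D^3\Big(\frac m{D^6}+2^{rh}\sum_l\tau_l\Big).$$
The sum of the right side over $D_0\le D\le D_1$ is $O(m)+O_h((\log n)^4)$. Values of $Z_i$ below $D_0$ contribute $O(m)$. This proves the lemma. □

Lemma 7.1 controls typical subcubes. We need a bound for all of them.

LEMMA 7.2. *There is $K$, depending only on $\Sigma$, with the following property. Let $N$ be large enough in terms of $h_1$, and let $k$ be large. Then, with probability at least $9/10$, every subcube $Q'$ of $Q_i(w)$ of relative depth at most $h_1$ satisfies $Y(Q')\le Y_i+K$.*

*Proof.* Put $R=Q_i(w)$ and
$$U=\{w'\in R:\ Y(Q_{i+N}(w'))\ge Y(R)+K/2\}.$$
By Lemma 7.1, the expected density of $U$ in $R$ is at most $2C_1/K$.

Let $h'$ be uniform on $\{1,\dots,N-h_1\}$, and put $R'=Q_{i+h'}(w)$. The laws of $R'$ and $R$ differ by $o(1)$, so it suffices to prove the assertion for $R'$. Outside an event of probability $4C_1/K+O(1/(N-h_1))$, we have $Y(R')\ge Y(R)-K/4$ and $3R'\subset R$.

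Suppose that these two conditions hold, and that $Y(Q')>Y(R')+K$ for some $Q'\subset R'$ of relative depth at most $h_1$. By Lemma 4.4, a proportion $\kappa$ of $3Q'$ satisfies
$$Y(Q_{i+N}(w'))\ge Y(Q')-C-1.$$
(This is trivial if $X(Q')$ is at the floor.) If $K\ge4(C+1)$, all these points belong to $U$.

Hence $U$ has density at least $\kappa$ in a dyadic cube $Q''\subset3R'$ of the same side as $Q'$. Let $R''$ be the ancestor of $Q''$ with the same side as $R'$. It is one of the $3^r$ cubes making up $3R'$. There are two possibilities.

- The density of $U$ in $R''$ is at least $\kappa/2$. By Markov's inequality this has probability $O(C_1/(\kappa K))$.
- The densities of $U$ in $Q''$ and $R''$ differ by at least $\kappa/2$. Given $R$, the densities along a random nested sequence of dyadic cubes form a martingale in $[0,1]$. Its squared increments have total expectation at most one. Averaging over $h'$ shows that this possibility has probability $O_{h_1}(1/N)$.

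Choose $K$ large, and then $N$ large. □

*Proof of Proposition* 2.4. Choose constants in the following order:
$$K'=100\cdot2^rC_1,\qquad a=\lceil K+K'\rceil+3,\qquad h_0=h_0(a),$$
$$K''=100\cdot2^{rh_0}C_1,\qquad h_1=a+h_0+\lceil K+K''\rceil+8.$$
Then choose $N$ as in Lemma 7.2. All these constants, and hence $\delta=1/N$, depend only on $\Sigma$.

By Lemmas 7.1 and 7.2, there is an admissible cube $R$ with the following properties.

- Every subcube of relative depth at most $h_1$ has $Y\le Y(R)+K$.
- The corner subcube has $Y(R^{(1)})\ge Y(R)-K'$.
- Every subcube of relative depth $h_0$ has $Y\ge Y(R)-K''$.

Put $E=2^{X(R)-h_0-K''-1}$. The subcubes of relative depth $h_1$ have $X\le\log E-7$. This gives (iii) of Proposition 5.1. It also shows that $\log E$ is above the floor, so $E\ge k^{\alpha(1-\gamma)}$.

The subcubes of relative depth $h_0$ have $X\ge\log E+1$, which gives (i). Finally, $X(R^{(a)})\le X(R^{(1)})-2$, which gives (ii).

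Apply Proposition 5.1 to the cubes $R$, and diagonalize as $\eta\to0$. We obtain a clean $(j+1)$-sequence whose cubes have side at most $k$ and satisfy $H_\infty\ge k^{\alpha(1-\gamma)-o(1)}$. Thus $\alpha_{j+1}\ge\alpha(1-\gamma)$. Letting $\gamma\to0$ completes the proof. □

## 8. Remarks and questions

1. Do Theorems 1.1 and 1.3 hold for two generators? We used $r\ge5$ in Theorem B and in the summability of $\rho_i$. Step 3 of Proposition 5.1 also needs $r\ge4$. For the multipliers 2 and 3, even the Kazhdan property of $\{2^a3^b\}$ is open; see [9].

2. Does Theorem 1.1 hold for every $\delta<1$? By Theorem 1.3, a counterexample would have $\limsup I_\mu(x,k)/\varphi(k)\in\{0,\infty\}$ almost everywhere, for every gauge $\varphi$. The obstacle in our proof is condition (iii) of Proposition 5.1. A few short blocks of digits might carry a fixed share of the entropy of a long one.

3. Our $\delta$ is not explicit, because $\kappa_0$ is obtained by contradiction. An explicit value for the first five primes would be of interest.

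4. The method needs more information than the $O(\log k)$ bits that specify a position in a cube. Can an ergodic invariant measure be nonatomic and satisfy $I_\mu(x,k)=O(\log k)$? This case of Furstenberg's conjecture seems to require a different idea. For related constraints on possible counterexamples, see [4].
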